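\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Cla}[Thm]{Claim}
\theoremstyle{remark}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cH}{\mathcal H}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title{Topological Entropy of Birational Surface Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the topological entropy of every birational self-map of a smooth complex projective surface is the logarithm of its dynamical degree. This was known under an energy condition, which fails in general. After finitely many blow-ups, the entropy is approximated by horseshoes that avoid the indeterminacy points.
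\end{abstract}

\maketitle

\section{Introduction}

The topological entropy of a holomorphic self-map of a projective manifold is the logarithm of its largest dynamical degree, by theorems of Gromov \cite{Gromov} and Yomdin \cite{Yomdin}. Friedland \cite{Friedland} proposed the same formula for rational maps. Dinh and Sibony \cite{DS} proved the upper bound in general. The lower bound may fail, since volume growth can be absorbed by the indeterminacy set. Guedj \cite{Guedj1} gave examples of this, and conjectured that the formula holds, with a unique measure of maximal entropy, whenever one dynamical degree is strictly larger than the others. He proved it when that degree is the topological degree \cite{Guedj2}. The basic remaining case is that of birational maps of surfaces. In the present paper we prove the entropy formula for all of them.

\begin{Def}\label{def1}
Let $X$ be a smooth complex projective surface, $f$ a birational self-map of $X$, and $g=f^{-1}$. Denote by $I^+$ and $I^-$ the finite indeterminacy sets of $f$ and $g$. The \emph{dynamical degree} of $f$ is
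$$\lambda=\lambda(f)=\lim_{n\to\infty}\big\|(f^n)^*|_{H^{1,1}(X,\mathbb R)}\big\|^{1/n}\geq1 .$$
It is invariant under birational conjugacy. Let $\Omega$ be the set of points whose full orbit is defined and misses $I^+\cup I^-$. The \emph{topological entropy} $h_{top}(f)$ is defined by Bowen's formula, with $(n,r)$-separated subsets of $\Omega$. The map $f$ is \emph{algebraically stable} if
$$g^k(I^+)\cap I^-=\emptyset\quad\text{and}\quad f^k(I^-)\cap I^+=\emptyset\qquad\text{for all }k\geq0 .$$
\end{Def}

Diller and Favre \cite{DF} showed that $f$ becomes algebraically stable after finitely many blow-ups. For stable maps with $\lambda>1$, Bedford and Diller \cite{BD} constructed a mixing hyperbolic measure under the quantitative condition
\begin{equation}\label{BD}
\sum_{k\geq0}\lambda^{-k}\log d\big(g^k(I^+),I^-\big)>-\infty ,
\end{equation}
and Dujardin \cite{Duj} proved that this measure has entropy $\log\lambda$. Extensions under related integrability hypotheses are due to Diller, Dujardin and Guedj \cite{DDG} and to De Th\'elin and Vigny \cite{DV}. Jonsson and Reschke \cite{JR} verified \eqref{BD}, on a suitable model, for maps defined over number fields. However, \eqref{BD} fails for some stable maps of $\PP^2$, as Buff showed \cite{Buff}. To our knowledge, even the positivity of the entropy has not been established for a general birational surface map with $\lambda>1$.

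Our main result needs no such hypothesis.

\begin{Thm}\label{thm1}
Let $f$ be a birational self-map of a smooth complex projective surface. Then
$$h_{top}(f)=\log\lambda(f).$$
If $\lambda(f)>1$, this number is the supremum of the entropies of the ergodic measures that give no mass to algebraic curves.
\end{Thm}

It follows from a stronger statement on a stable model.

\begin{Thm}\label{thm2}
Let $f$ be algebraically stable with $\lambda>1$. For every $\varepsilon>0$ there is a compact set $\Lambda\subset X\setminus(I^+\cup I^-)$ with $f(\Lambda)=\Lambda$ and $h_{top}(f|_\Lambda)>\log\lambda-\varepsilon$.
\end{Thm}

We do not prove that the supremum in Theorem \ref{thm1} is attained. That part of Guedj's conjecture is left open.

The plan of the proof has a loose parallel in the work of Liao, Sun and Wang \cite{LSW} on upper semi-continuity of entropy. They replace the supremum of the local entropy by its integral against a measure. It then suffices to control the dynamics on an open set that is large for all the measures under consideration, while the complement is charged according to its mass. We work with the area of the iterates of a curve. Instead of estimating how closely orbits approach $I^+$, which is what \eqref{BD} does, we discard the parts of the curve that come too close and estimate the integrated cost of doing so. In \cite{LSW} the uniformity comes from domination. Here it comes from the fact that $g$ is holomorphic along the backward orbit of $I^+$. This lets us compute the cost of a cut $N$ steps in the past, when the curve was about $\lambda^N$ times smaller.

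The tools are classical. Cutting off a curve and controlling the boundary terms by the Cauchy--Schwarz inequality goes back to Ahlfors, and was used in complex dynamics by Bedford and Smillie \cite{BS}. Treating a small hole as a perturbation of a leading eigenvalue is familiar from open systems, see \cite{KL}.

In Section 2 we collect the background and prove four lemmas on area and entropy. In Section 3 we prove Theorems \ref{thm2} and \ref{thm1}. In Section 4 we deduce the existence of horseshoes and the growth rate of saddle points.

\section{Preliminaries}

Fix an embedding of $X$ in a projective space and let $\omega$ be the Fubini--Study form. We use the chordal distance $d(x,y)=\|x\wedge y\|/(\|x\|\|y\|)\leq1$. For each $y$ there is an affine chart $Z$ of the projective space, centered at $y$, in which
\begin{equation}\label{chart}
d(\cdot,y)^2=\frac{\|Z\|^2}{1+\|Z\|^2},\qquad \omega=\tfrac12dd^c\log(1+\|Z\|^2).
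\end{equation}
Hence $\tau_y=\log d(\cdot,y)$ satisfies $\tau_y\leq0$ and $dd^c\tau_y\geq-\omega$. The distance to the empty set is taken to be $1$.

If $f$ is holomorphic at $x$ and $g$ is holomorphic at $f(x)$, then $g\circ f$ is the identity near $x$. In particular, a birational map sends its critical set into the finite indeterminacy set of its inverse. We use the following published results.

\begin{itemize}
\item[(A)] $h_{top}(f)\leq\log\lambda(f)$ \cite{DS}.
\item[(B)] There is a composition of point blow-ups $\pi:X'\to X$ such that $\pi^{-1}f\pi$ is algebraically stable \cite[Theorem 0.1]{DF}.
\item[(C)] If $f$ is algebraically stable and $\lambda>1$, then $\lambda$ is a simple eigenvalue of $f^*$ on $H^{1,1}(X,\mathbb R)$, it has a nef eigenvector, and all other eigenvalues have modulus at most $1$ \cite[Theorems 0.3 and 5.1]{DF}.
\end{itemize}

Let $S$ be a compact Riemann surface. For a real function $v$ write $|dv|^2=dv\wedge d^cv\geq0$. A \emph{weight} is a smooth function $W:S\to[0,1]$, and its \emph{energy} is
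$$E(W)=\int_S|dW|^2 .$$
For two weights $W$ and $B$,
\begin{equation}\label{product}
E(WB)\leq2E(W)+2\int W^2|dB|^2 .
\end{equation}
The first lemma is a form of Caccioppoli's inequality.

\begin{Lem}\label{lemC}
Let $W$ be a weight, $E=E(W)$, and $\Theta\geq0$ a smooth $(1,1)$-form on $S$. Put $a=\int W^2\Theta$.

(1) Let $v$ be smooth near $\supp W$. Assume that on $\supp W$ it satisfies $dd^cv\geq-\Theta$ and takes values in an interval of length $M$. Then
$$\int W^2|dv|^2\leq2Ma+4M^2E,\qquad \Big|\int W^2dd^cv\Big|\leq3\sqrt{MEa}+4ME .$$

(2) Let $v=\frac12\log F$, where $F$ is smooth near $\supp W$ and $0\leq F\leq1$. Assume that $dd^cv\geq-\Theta$ where $F>0$. Then for $M\geq1$,
$$\int_{\{v\geq-M\}}W^2|dv|^2\leq64\,(Ma+M^2E).$$
\end{Lem}

\begin{proof}
(1) We may assume $0\leq v\leq M$ on $\supp W$. Put $J=\int W^2|dv|^2$. By Stokes' formula and the Cauchy--Schwarz inequality,
$$-Ma\leq\int W^2v\,dd^cv\leq-J+2M\sqrt{EJ}\leq-\tfrac12J+2M^2E .$$
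This is the first inequality. The second follows from $|\int W^2dd^cv|\leq2\sqrt{EJ}$.

(2) The function $\tilde v=\frac12\log(F+e^{-2M})$ is smooth and takes values in an interval of length $2M$. Where $F>0$, it is a convex function of $v$ with derivative in $[0,1]$. Where $F=0$, it has a minimum. So $dd^c\tilde v\geq-\Theta$. Since $|dv|^2\leq4|d\tilde v|^2$ on $\{v\geq-M\}$, the conclusion follows from (1).
\end{proof}

\begin{Lem}\label{lemball}
There is an absolute constant $C$ with the following property. Let $x:S\to X$ be holomorphic, $W$ a weight, and $a=\int W^2x^*\omega$. For $y\in X$ and $0<r\leq\frac12$,
$$\int_{\{d(x,y)\leq r\}}W^2x^*\omega\leq Cr\,\big(a+E(W)\big).$$
\end{Lem}

\begin{proof}
The function $v=\frac12\log(d(\cdot,y)^2+r^2)$ is smooth and has oscillation at most $M=1+|\log r|$. By \eqref{chart},
$$\omega+dd^cv=\tfrac12dd^c\log\big(r^2+(1+r^2)\|Z\|^2\big).$$
This form is nonnegative, and it is at least $cr^{-2}\omega$ on $\{d(\cdot,y)\leq r\}$ for an absolute constant $c>0$. By Lemma \ref{lemC}(1), the integral in the statement is at most
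$$c^{-1}r^2\Big(a+\int W^2dd^c(v\circ x)\Big)\leq Cr^2M\big(a+E(W)\big).$$
Finally, $rM$ is bounded.
\end{proof}

The next lemma is a holomorphic case of Yomdin's theorem \cite{Yomdin}. We include a proof because $f$ is not defined everywhere.

\begin{Lem}\label{lemY}
Let $K\subset X\setminus I^+$ be compact, and let $S\subset X$ be a smooth compact curve such that no forward orbit starting in $S$ meets $I^+$. Put $x_t=f^t|_S$ and
$$K_n=\{x: f^t(x)\in K\text{ for }0\leq t\leq n\},\qquad K_\infty=\bigcap_nK_n .$$
If $K_\infty\neq\emptyset$, then
$$\limsup_{n\to\infty}\frac1n\log\int_{S\cap K_n}x_n^*\omega\leq h_{top}(f|_{K_\infty}).$$
\end{Lem}

\begin{proof}
Choose $r_0<\frac14$ and $D\geq2$ such that $f$ is defined and $D$-Lipschitz on the closed $r_0$-neighborhood of $K$. Fix $q\geq1$ and put $r=r_0D^{-q}/8$. In this proof, $C$ is independent of $q$ and $n$.

We first bound the area of a Bowen ball. Let $z_0\in S\cap K_n$, let $p_t=x_t(z_0)$, and let $Z_t$ be the chart \eqref{chart} centered at $p_t$. Where they are defined, the functions
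$$v_t=\tfrac12\log\big(1+r^{-2}\|Z_t\circ x_t\|^2\big)$$
are smooth and subharmonic. Fix a smooth $\beta:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $iq\leq n$ put $W_i=\prod_{l=0}^i\beta(v_{lq})$, each factor being extended by zero. Then $W_i=1$ on
$$B=\{z\in S: d(x_t(z),p_t)\leq r\text{ for }0\leq t\leq n\}.$$
On $\supp W_i$ we have $d(x_{iq},p_{iq})\leq8r$, and hence $d(x_{iq+s},p_{iq+s})\leq8rD^s\leq r_0$ for $s\leq q$ and $iq+s\leq n$. So, if $(i+1)q\leq n$, then $0\leq v_{(i+1)q}\leq Cq$ on $\supp W_i$. Lemma \ref{lemC}(1) with $\Theta=0$, together with \eqref{product}, gives
$$E(W_{i+1})\leq Cq^2E(W_i).$$
Also $E(W_0)$ is bounded by a constant $C_q$ that does not depend on $z_0$. For $i=\lfloor n/q\rfloor$, the form $x_n^*\omega$ has on $\supp W_i$ the potential $\frac12\log(1+\|Z_n\circ x_n\|^2)$, with values in $[0,1]$. Therefore
\begin{equation}\label{local}
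\int_Bx_n^*\omega\leq4E(W_i)\leq4C_q(Cq^2)^{n/q}.
\end{equation}

We now count Bowen balls. Fix $j$ and cover $K_\infty$ by the minimal number $R_j$ of open $(j,r/2)$-Bowen balls centered in $K_\infty$. By compactness they cover $K_{j'}$ for some $j'\geq j$. Cutting orbits into blocks of length $j$, we cover $S\cap K_n$ by $O(R_j^{n/j})$ sets of the form $B$. Since $\limsup_j\frac1j\log R_j\leq h_{top}(f|_{K_\infty})$, the limit superior in the statement is at most $h_{top}(f|_{K_\infty})+\frac1q\log(Cq^2)$, by \eqref{local}. Let $q\to\infty$.
\end{proof}

We also recall the standard comparison of metric and topological entropy (compare \cite{Katok,Guedj1}).

\begin{Lem}\label{lemvar}
If $\mu$ is an ergodic invariant probability measure with $\mu(\Omega)=1$, then $h_\mu(f)\leq h_{top}(f)$.
\end{Lem}

\begin{proof}
Let $\xi$ be a finite Borel partition of $X$ with $\mu(\partial\xi)=0$, and let $\gamma>0$. For small $r$, the set $U$ of points whose closed $r$-ball is not contained in one atom has measure less than $\gamma$. By the theorems of Birkhoff and Shannon--McMillan--Breiman, for large $n$ there is $G\subset\Omega$ with $\mu(G)>\frac12$ such that each point of $G$ visits $U$ at most $\gamma n$ times before time $n$, and lies in an atom of $\xi^n=\bigvee_{t<n}f^{-t}\xi$ of measure at most $e^{-n(h_\mu(f,\xi)-\gamma)}$. An $(n,r)$-Bowen ball centered in $G$ meets at most $(\sharp\xi)^{\gamma n}$ atoms of $\xi^n$. So a maximal $(n,r)$-separated subset of $G$ has at least $\frac12e^{n(h_\mu(f,\xi)-\gamma-\gamma\log\sharp\xi)}$ points. Let $\gamma\to0$ and take the supremum over $\xi$.
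\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

Until the proof of Theorem \ref{thm1}, we assume that $f$ is algebraically stable and $\lambda>1$. Then $g$ is holomorphic at every point $g^k(p)$ with $p\in I^+$ and $k\geq0$. Likewise, $f$ is holomorphic along the forward orbit of $I^-$.

By Bertini's theorem we can fix a smooth hyperplane section $S$ that avoids the countable set $\bigcup_{k\geq0}\big(g^k(I^+)\cup f^k(I^-)\big)$. No forward orbit starting in $S$ meets $I^+$. Indeed, if the orbit of $z$ first met $I^+$ at $p=f^t(z)$, we would have $z=g^t(p)$. So all the maps $x_t=f^t|_S:S\to X$, $t\geq0$, are holomorphic and miss $I^+$.

The main step is the following proposition.

\begin{Prop}\label{prop1}
For every $\delta>0$ there is a compact set $K\subset X\setminus(I^+\cup I^-)$ such that
$$\limsup_{n\to\infty}\Big(\int_{S\cap K_n}x_n^*\omega\Big)^{1/n}\geq\lambda-\delta .$$
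\end{Prop}

The proof uses two large parameters. An integer $N$, the time between two cuts, is chosen first. A number $L$, the logarithmic depth of the cuts, is chosen last. The letter $C$ denotes constants that depend on neither $N$ nor $L$, and $C_N$ denotes constants that may depend on $N$ but not on $L$. No constant depends on the time.

We begin with the germs of $g^N$ along the backward orbit of $I^+$. The normal form below is of the kind studied by Favre \cite{Favre}.

\begin{Lem}\label{lemgerm}
There are positive integers $k_0,q_0,\ell$ with the following property. Let $N$ be a positive multiple of $q_0$ and let $y=g^j(p)$, with $p\in I^+$ and $j\geq k_0$. Then one of the following holds.

(i) $y$ is an attracting periodic point of $g$.

(ii) There are holomorphic coordinates $\varphi_y$ centered at $y$ and $\psi_y$ centered at $y'=g^N(y)$ such that
$$\psi_y\circ g^N\circ\varphi_y^{-1}(\zeta,w)=(\zeta,\zeta^mw),\qquad0\leq m\leq\ell N .$$
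Moreover $y'=y$ if $m\geq1$.
\end{Lem}

\begin{proof}
As $I^+$ is finite, we can choose $k_0$ such that, for each $p\in I^+$, either $g^{k_0}(p)$ is periodic or $g^j(p)\notin I^+$ for all $j\geq k_0$. In the second case $g^N$ is a local biholomorphism at $y$, and (ii) holds with $m=0$. Let $q_0$ be a common multiple of the periods occurring in the first case.

Suppose that $y$ is periodic, and let $G$ be the germ of $g^{q_0}$ at $y$. If $DG(y)$ is invertible, then (ii) holds with $m=0$. If $DG(y)$ is nilpotent, then (i) holds. Otherwise there are coordinates $(z_0,w)$ in which $DG(y)=\operatorname{diag}(\alpha,0)$ with $\alpha\neq0$. Put $z=z_0\circ G$, so that $(z,w)$ are also coordinates. The critical set of $G$ is a nonempty germ of curve, and it is mapped to $y$ because $g^{q_0}$ is birational. It is thus contained in the smooth germ $\{z=0\}$, and therefore equal to it. The function $z\circ G$ vanishes on $\{z=0\}$ and has nonzero differential at $y$. Hence
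$$z\circ G=z\cdot\text{unit},\qquad\operatorname{Jac}G=z^{\ell_y}\cdot\text{unit}$$
for some $\ell_y\geq1$.

Let $s=N/q_0$, $m=s\ell_y$ and $\zeta=z\circ G^s$. Then $\zeta=z\cdot\text{unit}$ and $\operatorname{Jac}G^s=\zeta^m\cdot\text{unit}$. In the coordinates $(\zeta,w)$ at the source and $(z,w)$ at the target, $G^s=(\zeta,H(\zeta,w))$ with $\partial_wH=\zeta^m\cdot\text{unit}$. Integrating in $w$ gives $H=H(\zeta,0)+\zeta^m\tilde w$, where $\tilde w=w\cdot\text{unit}$. Take $\varphi_y=(\zeta,\tilde w)$ and $\psi_y=(z,w-H(z,0))$. Only finitely many periodic points occur, and we let $\ell$ bound the numbers $\ell_y$.
\end{proof}

We now define the cuts. Let $N$ be a multiple of $q_0$ and put
$$Y^+=\bigcup_{k_0\leq j<k_0+N}g^j(I^+),\qquad Y^-=\bigcup_{0\leq j<N}f^j(I^-).$$
These sets have at most $CN$ points. For $y\in Y^+$ let $\varphi_y$ be given by Lemma \ref{lemgerm}(ii), or be any coordinates centered at $y$ in case (i). Fix a smooth $\rho:\mathbb R\to[0,1]$ with $\rho=0$ on $(-\infty,-2]$, $\rho=1$ on $[-1,\infty)$ and $|\rho'|\leq2$. Define
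$$\chi_y^+=\rho\big(L^{-1}\log\|\varphi_y\|\big)\quad(y\in Y^+),\qquad\chi_y^-=\rho\big(L^{-2}\tau_y\big)\quad(y\in Y^-),$$
where $\chi_y^+$ is extended by $1$ outside the chart. For large $L$ these functions are smooth on $X$. Let $\chi$ be their product, and define weights on $S$ by
$$W_k=\prod_{i=0}^k\chi\circ x_{iN},\qquad k\geq0 .$$
Since $S$ misses $Y^+\cup Y^-$, we have $W_0\equiv1$ for large $L$.

\begin{Lem}\label{lemdepth}
If $L$ is large enough, depending on $N$, then for all $k\geq0$ and $z\in\supp W_k$,
\begin{align*}
d(x_t(z),I^+)&\geq e^{-3L}&&\text{for }0\leq t<(k+1)N,\\
d(x_t(z),I^-)&\geq e^{-3L^2}&&\text{for }0\leq t\leq kN .
\end{align*}
\end{Lem}

\begin{proof}
For $t<k_0$ the first inequality holds because $x_t(S)$ misses $I^+$. Let $t\geq k_0$ and suppose that $d(x_t(z),p)<e^{-3L}$ with $p\in I^+$. Choose $j\in[k_0,k_0+N)$ such that $N$ divides $t-j$. Then $0\leq t-j\leq kN$ and $y=g^j(p)\in Y^+$. Since $g$ is holomorphic along the orbit of $p$, we have $x_{t-j}(z)=g^j(x_t(z))$ and
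$$\|\varphi_y(x_{t-j}(z))\|\leq C_Ne^{-3L}<e^{-2L}.$$
So $W_k$ vanishes near $z$, a contradiction.

Suppose next that $d(x_t(z),p)<e^{-3L^2}$ with $p\in I^-$ and $t\leq kN$. Choose $j\in[0,N)$ such that $N$ divides $t+j$. Then $t+j\leq kN$ and $d(x_{t+j}(z),f^j(p))\leq C_Ne^{-3L^2}<e^{-2L^2}$. Again $W_k$ vanishes near $z$.
\end{proof}

The next lemma is the key estimate. In it, the area at the time of the new cut is divided by $L^2$. Only the area $N$ steps earlier appears with the factor $1/L$.

\begin{Lem}\label{lemenergy}
Let $L$ be large enough, depending on $N$. For $k\geq0$ put $n=(k+1)N$ and
$$E=E(W_k),\qquad a=\int W_k^2\,x_{n-N}^*\omega,\qquad a'=\int W_k^2\,x_n^*\omega .$$
Then
\begin{align}
E(W_{k+1})&\leq CN^4\Big(E+\frac aL+\frac{a'}{L^2}\Big),\label{energy}\\
\int(W_k^2-W_{k+1}^2)\,x_n^*\omega&\leq CNe^{-L/2}(a'+E).\label{loss}
\end{align}
\end{Lem}

\begin{proof}
Write $W=W_k$. The function $\chi$ equals $1$ outside the balls of radius $e^{-L/2}$ centered at $Y^+\cup Y^-$. So \eqref{loss} follows from Lemma \ref{lemball}.

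To prove \eqref{energy} we treat the factors of $\chi$ one at a time. For $y\in Y^-$, Lemma \ref{lemC}(2), applied to $\tau_y\circ x_n$ with $M=2L^2$, gives
\begin{equation}\label{minus}
\int W^2|d(\chi_y^-\circ x_n)|^2\leq C(E+a'/L^2).
\end{equation}

Let $y\in Y^+$ be an attracting periodic point of $g$. Its cycle misses $S$ and $I^-$. Hence $y$ has a neighborhood $V$ all of whose forward $g$-orbits miss $S$ and $I^-$. If $x_n(z)\in V$, then $z=g^n(x_n(z))$ lies on such an orbit, which is absurd. So $\chi_y^+\circ x_n\equiv1$ for large $L$, independently of $n$.

Now let $y\in Y^+$ be as in Lemma \ref{lemgerm}(ii). Put
$$\Sigma=\{z\in\supp W: e^{-2L}\leq\|\varphi_y(x_n(z))\|\leq e^{-L}\}.$$
Then
\begin{equation}\label{shell}
\int W^2|d(\chi_y^+\circ x_n)|^2\leq\frac4{L^2}\int_\Sigma W^2\big|d\log\|\varphi_y\circ x_n\|\big|^2 .
\end{equation}
Near $\Sigma$ we have $x_{n-N}=g^N\circ x_n$, and on $\Sigma$ we have $d(x_{n-N},y')\leq C_Ne^{-L}\leq e^{-L/2}$. We localize at time $n-N$ by means of the weight
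$$B=1-\rho\big(4L^{-1}\tau_{y'}\circ x_{n-N}\big).$$
It equals $1$ on $\Sigma$, and $d(x_{n-N},y')\leq e^{-L/4}$ on its support. By \eqref{product} and Lemma \ref{lemC}(2) with $M=L/2$,
\begin{equation}\label{WB}
E(WB)\leq C(E+a/L).
\end{equation}
This constant does not depend on $N$, because $dd^c\tau_{y'}\geq-\omega$ for every $y'$.

For large $L$, the functions $(z_1,z_2)=\psi_y\circ x_{n-N}$ are holomorphic near $\supp B$ and have modulus at most $\frac12$ there. So
$$v_1=\tfrac12\log\big(|z_1|^{2m+2}+|z_2|^2\big),\qquad v_2=\log|z_1|$$
satisfy the hypotheses of Lemma \ref{lemC}(2) for the weight $WB$, with $\Theta=0$. Near $\Sigma$, writing $(\zeta,w)=\varphi_y\circ x_n$, we have $(z_1,z_2)=(\zeta,\zeta^mw)$. Hence
\begin{equation}\label{difference}
\log\|\varphi_y\circ x_n\|=v_1-mv_2 ,
\end{equation}
where the last term is omitted if $m=0$.

If $m\geq1$, then $y'=y$ and $W$ contains the factor $\chi_y^+\circ x_{n-N}$. Thus $\|(z_1,z_2)\|\geq C_N^{-1}e^{-2L}$ on $\Sigma$. Since $|z_2|\leq|z_1|$ there, we get $v_2\geq-3L$ on $\Sigma$. For every $m\geq0$, it follows that $v_1\geq-(3m+2)L$ on $\Sigma$. Lemma \ref{lemC}(2) and \eqref{difference} now give
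$$\int_\Sigma W^2\big|d\log\|\varphi_y\circ x_n\|\big|^2\leq C(m+1)^2L^2E(WB).$$
Combining this with \eqref{shell}, \eqref{WB} and $m\leq\ell N$, we obtain
\begin{equation}\label{plus}
\int W^2|d(\chi_y^+\circ x_n)|^2\leq CN^2(E+a/L).
\end{equation}

The function $\chi$ has at most $CN$ factors, all with values in $[0,1]$. So $|d(\chi\circ x_n)|^2$ is at most $CN$ times the sum of the corresponding terms for the factors. Now \eqref{energy} follows from \eqref{product}, \eqref{minus} and \eqref{plus}.
\end{proof}

We next compare weighted areas at consecutive times. Choose K\"ahler forms $\omega_1=\omega,\omega_2,\dots,\omega_s$ whose classes form a basis of $H^{1,1}(X,\mathbb R)$. Let $\cH$ be their span, and let $A:\cH\to\cH$ be the linear map induced by $f^*$. For a weight $W$ and $t\geq0$, define $\Phi^W_t\in\cH^*$ by
$$\Phi_t^W(\alpha)=\int_SW^2\,x_t^*\alpha .$$
Every form in $\cH$ is bounded by a multiple of $\omega$. So, for a fixed norm $|\cdot|$ on $\cH^*$,
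\begin{equation}\label{norm}
C^{-1}|\Phi_t^W|\leq\Phi_t^W(\omega)\leq C|\Phi_t^W| .
\end{equation}

\begin{Lem}\label{lemstep}
Let $L$ be large enough, depending on $N$. If $W=W_k$ and $t<(k+1)N$, then
$$|\Phi^W_{t+1}-A^*\Phi^W_t|\leq C\Big(\sqrt{L\,E(W)\,|\Phi^W_t|}+L\,E(W)\Big).$$
\end{Lem}

\begin{proof}
Let $\pi_1:\Gamma\to X$ be a composition of blow-ups over $I^+$ such that $\pi_2=f\circ\pi_1$ is holomorphic. The class of $\pi_2^*\omega_i-\pi_1^*A\omega_i$ is killed by $(\pi_1)_*$, so it is a real combination of the classes of the exceptional curves $D$ of $\pi_1$. Let $s_D$ be a section defining $D$, and fix a smooth metric on its line bundle. By the Poincar\'e--Lelong formula and the $dd^c$-lemma,
$$f^*\omega_i=A\omega_i+dd^cu_i\quad\text{on }X\setminus I^+,$$
where $u_i\circ\pi_1$ is the sum of a smooth function and a combination of the functions $\log\|s_D\|$. Since $d(\pi_1(\cdot),I^+)\leq C\|s_D\|$, we have
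$$|u_i|\leq C\big(1+|\log d(\cdot,I^+)|\big),\qquad dd^cu_i\geq-A\omega_i\geq-C\omega .$$
By Lemma \ref{lemdepth}, $|u_i\circ x_t|\leq CL$ on $\supp W$. Moreover,
$$\Phi^W_{t+1}(\omega_i)-\Phi^W_t(A\omega_i)=\int W^2dd^c(u_i\circ x_t).$$
We conclude by Lemma \ref{lemC}(1) and \eqref{norm}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1}]
Fix $\sigma\in(1,\lambda)$. We may assume $\delta<(\lambda-\sigma)/2$. By (C) there is $\theta\in\cH$, with nonzero nef class, such that $A\theta=\lambda\theta$. There is also $e\in\cH^*$ with $A^*e=\lambda e$ and $e(\theta)=1$. Write each $\Phi\in\cH^*$ as $\Phi(\theta)e+\Phi^0$. The subspace $\{\Phi(\theta)=0\}$ is $A^*$-invariant, with spectral radius at most $1$. So it carries a norm with $\|A^*\Phi^0\|\leq\sigma\|\Phi^0\|$.

Put $\Phi_t=\Phi_t^{W_k}$ with $k=\lfloor t/N\rfloor$, and $b_t=\Phi_t(\theta)$. As $W_0\equiv1$, the functional $\Phi_0$ is integration over $S$ and does not depend on $N$ or $L$. Also $b_0>0$, because $S$ is ample and the class of $\theta$ is nef and nonzero. We rescale the norm so that $\|\Phi_0^0\|\leq b_0$, and we use on $\cH^*$ the norm
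$$|\Phi|=\max\{|\Phi(\theta)|,\|\Phi^0\|\}.$$

Let $\kappa\in(0,1)$ satisfy $C(\sqrt\kappa+\kappa)\leq\delta/2$, where $C$ is the constant of Lemma \ref{lemstep}.

\begin{Cla}\label{claim}
If $N$ is large enough, and then $L$ is large enough, the following hold for all $t\geq0$:
$$\|\Phi_t^0\|\leq b_t,\qquad L\,E(W_{\lfloor t/N\rfloor})\leq\kappa b_t,\qquad b_t\geq(\lambda-\delta)b_{t-1}\quad(\text{if }t\geq1).$$
\end{Cla}

The assertions hold for $t=0$, since $E(W_0)=0$. Assume them up to time $t$, so that $|\Phi_{t'}|=b_{t'}$ for $t'\leq t$. Let $k=\lfloor t/N\rfloor$ and $\Psi=\Phi_{t+1}^{W_k}$. Lemma \ref{lemstep} gives
$$|\Psi-A^*\Phi_t|\leq\tfrac\delta2b_t .$$
In particular $\Psi(\omega)\leq Cb_t$. If $N$ does not divide $t+1$, then $\Phi_{t+1}=\Psi$. If $t+1=(k+1)N$, then \eqref{loss} gives
$$|\Phi_{t+1}-\Psi|\leq CNe^{-L/2}b_t\leq\tfrac\delta2b_t$$
for large $L$. In both cases $|\Phi_{t+1}-A^*\Phi_t|\leq\delta b_t$. Therefore
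$$b_{t+1}\geq(\lambda-\delta)b_t\geq(\sigma+\delta)b_t\geq\|\Phi_{t+1}^0\| .$$
This proves the first and third assertions at time $t+1$.

If $N$ does not divide $t+1$, the weight is unchanged and $b_{t+1}\geq b_t$, so the second assertion persists. Suppose $t+1=(k+1)N$. In \eqref{energy} we then have
$$LE\leq\kappa b_{kN},\qquad a=\Phi_{kN}(\omega)\leq Cb_{kN},\qquad a'=\Psi(\omega)\leq Cb_{t+1}.$$
Since $b_{kN}\leq\sigma^{-N}b_{t+1}$, we get
$$L\,E(W_{k+1})\leq CN^4\big(\sigma^{-N}+L^{-1}\big)b_{t+1}.$$
Choose $N$, a multiple of $q_0$, with $CN^4\sigma^{-N}\leq\kappa/2$. Then choose $L$ so large that $CN^4/L\leq\kappa/2$ and all the earlier requirements hold. These choices do not depend on $t$, and the claim follows.

Let $K=\{x:d(x,I^+\cup I^-)\geq e^{-3L^2}\}$. By Lemma \ref{lemdepth}, $\supp W_k\subset S\cap K_{kN}$. By \eqref{norm} and Claim \ref{claim},
$$\int_{S\cap K_{kN}}x_{kN}^*\omega\geq\Phi_{kN}(\omega)\geq C^{-1}b_0(\lambda-\delta)^{kN}$$
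for all $k$. This proves the proposition.
\end{proof}

\begin{Rem}
Only the first $k_0+2N$ points of the backward orbits of $I^+$ enter the estimates, and $L$ is chosen after $N$. Later approaches of these orbits to $I^-$, however close, play no role. This is why no condition like \eqref{BD} is needed.
\end{Rem}

\begin{proof}[Proof of Theorem \ref{thm2}]
Choose $\delta>0$ with $\lambda-\delta>1$ and $\log(\lambda-\delta)>\log\lambda-\varepsilon$. Let $K$ be given by Proposition \ref{prop1}. The compact sets $K_n$ are nonempty and decreasing, so $K_\infty\neq\emptyset$. By Lemma \ref{lemY}, $h_{top}(f|_{K_\infty})\geq\log(\lambda-\delta)$. The compact set $\Lambda=\bigcap_{n\geq0}f^n(K_\infty)$ satisfies $f(\Lambda)=\Lambda$ and carries all invariant measures of $f|_{K_\infty}$. By the variational principle it has the same entropy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
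Now $f$ is an arbitrary birational self-map of $X$. By (A) it is enough to prove the lower bound when $\lambda>1$. Let $\pi:X'\to X$ be given by (B), and put $f'=\pi^{-1}f\pi$. Let $0<\varepsilon<\log\lambda$. Theorem \ref{thm2} and the variational principle give a compact set $\Lambda\subset X'$, on which $f'$ is a homeomorphism, and an ergodic measure $\nu$ on $\Lambda$ with $h_\nu(f')>\log\lambda-\varepsilon>0$. In particular $\nu$ has no atoms.

We show that $\nu$ gives no mass to curves. Suppose that $\nu(V)>0$ for an irreducible curve $V$. By Poincar\'e recurrence, for some $n\geq1$ infinitely many points of $V\cap\Lambda$ are mapped into $V$ by $(f')^n$. So $(f')^n$ induces a birational self-map of $V$, that is, an automorphism of its normalization. The normalized restriction of $\nu$ to $V$ is $(f')^n$-invariant, has entropy $nh_\nu(f')>0$, and lifts to the normalization. This is impossible, because automorphisms of compact Riemann surfaces have zero entropy.

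The map $\pi$ is an isomorphism outside finitely many curves, and $X\setminus\Omega$ is contained in a countable union of curves. Hence $\mu=\pi_*\nu$ is an ergodic $f$-invariant measure that gives no mass to curves, with $\mu(\Omega)=1$ and $h_\mu(f)=h_\nu(f')$. By Lemma \ref{lemvar} and (A),
$$\log\lambda-\varepsilon<h_\mu(f)\leq h_{top}(f)\leq\log\lambda .$$
Letting $\varepsilon\to0$ proves both assertions.
\end{proof}

\section{Horseshoes and saddle points without the energy condition}

Near the set $\Lambda$ of Theorem \ref{thm2}, the map $f$ is a biholomorphism. The usual results of smooth ergodic theory therefore apply there, even when \eqref{BD} fails. By a \emph{horseshoe} we mean a transitive, locally maximal, hyperbolic Cantor set. Let $P_n$ be the number of saddle points fixed by $f^n$ whose orbits miss $I^+\cup I^-$.

\begin{Cor}\label{cor}
Let $f$ be algebraically stable with $\lambda>1$. For every $\varepsilon>0$, $f$ has a horseshoe disjoint from $I^+\cup I^-$ with entropy larger than $\log\lambda-\varepsilon$. The saddle periodic points are Zariski dense, and
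$$\limsup_{n\to\infty}\frac1n\log P_n=\log\lambda .$$
\end{Cor}

\begin{proof}
We may assume $\varepsilon<\log\lambda$. By Theorem \ref{thm2} there is an ergodic measure $\nu$, with compact support disjoint from $I^+\cup I^-$, such that $h_\nu(f)>\log\lambda-\varepsilon$. It has two Lyapunov exponents $\chi_1\geq\chi_2$, each of real multiplicity two. Ruelle's inequality \cite{Ruelle}, applied to $f$ and to $g$, gives $\chi_1>0>\chi_2$. By Katok's theorem \cite{Katok}, in the form given in \cite{ACW} for any dimension, every neighborhood of the support of a hyperbolic ergodic measure of positive entropy contains horseshoes with entropy arbitrarily close to that of the measure. The proofs of these two results use the diffeomorphism only near the support. This gives the first assertion.

The periodic points of a horseshoe are saddles, they are dense in it, and their upper exponential growth rate is its entropy. Hence $\limsup\frac1n\log P_n\geq\log\lambda$. The opposite inequality holds for all isolated periodic points, by a theorem of Dinh, Nguyen and Truong \cite{DNT}. Finally, the proof of Theorem \ref{thm1} shows that a horseshoe of positive entropy is not contained in an algebraic curve. So neither is its set of periodic points.
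\end{proof}

Zariski density of periodic points, with no information on their type over $\mathbb C$, is due to Xie \cite{Xie}. Under \eqref{BD}, the asymptotic distribution of saddle points was found by Dujardin \cite{Duj}. Theorem \ref{thm1} and Corollary \ref{cor} apply in particular to the stable maps of $\PP^2$ constructed by Buff \cite{Buff}, for which \eqref{BD} fails.

As $\varepsilon\to0$, the depth $L$ may grow arbitrarily fast, at a rate governed by the distances in \eqref{BD}. The scale $r$ in the proof of Lemma \ref{lemY} then shrinks without control. For this reason our argument does not exclude a loss of entropy in the limit, and it does not produce a measure of maximal entropy.

\end{document}
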